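\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title[Algebraic diffeomorphisms]{Maximal complexity of conjugacy in a one-parameter family of algebraic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension at least $11$, we construct a compact manifold and a family $(f_t)_{t\in[0,1]}$ of volume-preserving diffeomorphisms, given by rational functions of the point and of $t$, on which topological conjugacy is a complete orbit equivalence relation. In particular, conjugacy of real-analytic diffeomorphisms of these manifolds is neither Borel nor classifiable by countable structures. For these manifolds this answers a question of Gorodetski.
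\end{abstract}

\maketitle

\section{Introduction}

Classification problems can be compared by means of Borel reducibility (see \cite{Gao}). For equivalence relations $E$ and $F$ on Polish spaces, one says that $E$ is \textbf{Borel reducible} to $F$, written $E\leq_B F$, if some Borel map $\varphi$ satisfies
$$
x\,E\,y\iff \varphi(x)\,F\,\varphi(y).
$$
Among the orbit equivalence relations of Borel actions of Polish groups there is a largest one \cite[Theorem 5.1.9]{Gao}. A relation which is bireducible with it is called a \textbf{complete orbit equivalence relation}. Examples are isomorphism of separable $C^*$-algebras \cite{Sabok} and homeomorphism of compact metric spaces \cite{Zielinski}. Such a relation is not smooth, not Borel, and not classifiable by countable structures.

Smale asked for a classification of the diffeomorphisms of a compact manifold $M$ up to topological conjugacy. This relation is a restriction of the conjugacy relation of the Polish group ${\rm Homeo}(M)$. So completeness is the strongest anti-classification theorem that can hold for any class of diffeomorphisms.

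Foreman and Gorodetski \cite{FG} showed that conjugacy of $C^\infty$-diffeomorphisms is not smooth when $\dim M\geq2$, and that graph isomorphism reduces to it when $\dim M\geq5$. Peng \cite{Peng} showed that it is not classifiable by countable structures when $\dim M\geq 2$, and later proved the same for minimal homeomorphisms of the $2$-torus \cite{Peng2}. Conjugacy is complete for homeomorphisms of the Hilbert cube \cite{BV} and for minimal homeomorphisms of arbitrary compact metric spaces \cite{Dai}.

The constructions in \cite{FG,Peng} glue together infinitely many independent pieces, which cannot be done analytically. Gorodetski \cite[Section 1.1.1]{Questions} therefore asked whether real-analytic diffeomorphisms can be classified, and whether their conjugacy relation is Borel. One can restrict the problem much further, to a family given by a formula with finitely many real parameters. Numerical invariants can already fail there. This was shown by Peng \cite{Peng} for rotations of the $2$-torus, and by Goncharuk \cite{Goncharuk} for orbital equivalence in a family of analytic vector fields. In both cases the lower bound is a countable Borel equivalence relation.

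We show that the maximal complexity is attained by a rational formula with one parameter. By an \textbf{algebraic manifold} we mean a compact connected nonsingular real algebraic set. A family $(f_\lambda)$ of diffeomorphisms is \textbf{algebraic} if $f_\lambda(x)$ and $f_\lambda^{-1}(x)$ are rational functions of $(\lambda,x)$ with nowhere vanishing denominators. The torus $\T^d$ is regarded as a product of unit circles.

\begin{theorem}\label{Main1}
Let $Z$ be an algebraic manifold of dimension at least $4$, and let $M=Z\times S^2\times\T^5$. There is an algebraic family $(f_t)_{t\in[0,1]}$ of diffeomorphisms of $M$ such that
$$
\{(t,t')\in[0,1]^2: f_t\text{ and }f_{t'}\text{ are topologically conjugate}\}
$$
is a complete orbit equivalence relation. Every $f_t$ preserves volume, is distal, and has no periodic points.
\end{theorem}

By the Nash--Tognoli theorem \cite[Chapter 14]{BCR}, $Z$ can be diffeomorphic to any closed connected manifold of dimension at least $4$. Every class of homeomorphisms which contains our family inherits the lower bound.

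\begin{corollary}
Let $M$ be as in Theorem \ref{Main1}. Topological conjugacy of real-analytic diffeomorphisms of $M$ is a complete orbit equivalence relation. The same holds for $C^k$-diffeomorphisms, $0\leq k\leq\infty$.
\end{corollary}

Theorem \ref{Main1} comes from a universality property of one six-parameter family, which is written down in \eqref{family}.

\begin{theorem}\label{Main2}
Let $Z$ be an algebraic manifold. There is an algebraic family $(f_{\vartheta,t})$, $(\vartheta,t)\in\T^5\times[0,1]$, of diffeomorphisms of $Z\times S^2\times\T^5$ with the following property. For every continuous path $(K_t)_{t\in[0,1]}$ of nonempty compact subsets of $Z$ there is a rationally independent $\vartheta$ such that, whenever $K_t$ and $K_{t'}$ are nowhere dense, the following are equivalent:
\begin{enumerate}
\item $f_{\vartheta,t}$ and $f_{\vartheta,t'}$ are topologically conjugate;
\item some homeomorphism of $Z$ maps $K_t$ onto $K_{t'}$.
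\end{enumerate}
\end{theorem}

The whole path $(K_t)$ is stored in the arithmetic of $\vartheta$. Our maps are skew products with two levels. Small divisors at the first level produce a function whose Fourier coefficients, after rescaling, approximate every nonnegative continuous function of the invariant coordinates and of $t$. Small divisors at the second level amplify a prescribed sequence of these coefficients, and everything else is a coboundary. The use of Liouville frequencies goes back to Furstenberg \cite{Furstenberg} and Anosov and Katok \cite{AK}, and the result is in the spirit of Boshernitzan's universal formulas \cite{Bosh}. The method needs the factor $S^2\times \T^5$, and it says nothing about surfaces or about typical $\vartheta$.

To pass from Theorem \ref{Main2} to Theorem \ref{Main1} we need a finite-dimensional version of Zielinski's theorem, which we prove in Section \ref{plane}. Section \ref{aux} defines the family, Section \ref{freq} chooses $\vartheta$, and Section \ref{final} proves the two theorems.

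\section{Preliminaries}

We write $\T=\R/\ZZ$ and $e(u)=e^{2\pi iu}$, and we identify $\T$ with the unit circle through $e$. A vector $\alpha\in\T^d$ is \textbf{rationally independent} if $\nu\cdot\alpha\neq0$ in $\T$ for all nonzero $\nu\in\ZZ^d$. By Kronecker's theorem, rotation by such a vector is minimal. The maximum norm of $\nu\in\ZZ^d$ is $|\nu|$, and the supremum norm of a function is $\|\cdot\|$. If $F(p,x)$ is a function with $x\in\T^d$, then $F_\nu(p)$ is its $\nu$-th Fourier coefficient in $x$. Spaces of nonempty compact sets carry the Hausdorff metric.

\begin{fact}[{\cite[Theorem 5.2.1]{BK}}]\label{BK}
Every Borel action of a Polish group on a standard Borel space is Borel isomorphic to a continuous action on a Polish space.
\end{fact}

The nonempty compact subsets of a square form a locally connected continuum \cite{IN}. The Hahn--Mazurkiewicz theorem then gives the following.

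\begin{fact}\label{path}
There is a continuous map from $[0,1]$ onto the space of nonempty compact subsets of $[-1,2]^2$.
\end{fact}

The next fact is Klee's trick \cite{Klee}. We recall the argument because we need compact support.

\begin{fact}\label{Klee}
Let $d\geq4$. Every homeomorphism $\psi:K\to K'$ between compact subsets of $\R^2\times\{0\}\subset\R^d$ extends to a compactly supported homeomorphism of $\R^d$.
\end{fact}

\begin{proof}
Extend $\psi$ and $\psi^{-1}$ to continuous maps $F,F':\R^2\to\R^2$. On $\R^2\times\R^2\times\R^{d-4}$ apply in turn the maps
$$
(u,v)\mapsto(u,v+F(u)),\quad (u,v)\mapsto(u+v-F'(v),v),\quad (u,v)\mapsto(u,v-u),
$$
leaving the last coordinates fixed. This sends $(a,0)$ to $(\psi(a),0)$ for $a\in K$. Each map is the time-one map of a continuous vector field which is tangent to a family of parallel planes and constant on each of them. Multiply the fields by a smooth compactly supported function equal to $1$ on a large ball. The new fields are Lipschitz on each plane and depend continuously on the plane, so they generate flows of homeomorphisms. Compose their time-one maps.
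\end{proof}

\section{Compact subsets of the plane}\label{plane}

\begin{theorem}\label{planar}
Every orbit equivalence relation of a Borel action of a Polish group is Borel reducible to the homeomorphism relation of nonempty compact subsets of $[-1,2]^2$.
\end{theorem}

See \cite{CG,DV} for earlier work on finite-dimensional compacta. Our proof uses three known devices: an approximate back-and-forth argument as in \cite{KS}, the representation of complete Erd\H{o}s space as the graph of a semicontinuous function \cite{KOT,DvM}, and the marking of closed sets by null sequences as in \cite{Zielinski}.

Fix a Polish group $G$ with a compatible left-invariant metric $d\leq1$, and put $\delta_g=d(g,\cdot)$. Let $E$ be the smallest closed subspace of the real space $\ell^\infty(G)$ which contains the constants and all $\delta_g$ and is closed under $\min$. It is separable, and $G$ acts on it isometrically by left translation. We have $g\delta_{g'}=\delta_{gg'}$ and $\|\delta_g-\delta_{g'}\|=d(g,g')$. Fix a countable dense set $D\subset E$ which contains $\delta_1$ and is closed under $\min$ and under addition of rational constants.

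Given positive rational weights $\mu(i)$, $i\in\N$, put $\mu(a)=\sum_{i\in a}\mu(i)$ and
$$
Y=\{a\subset\N:\mu(a)<\infty\},\qquad \rho(a,b)=\mu(a\sd b).
$$
The metric space $(Y,\rho)$ is complete, and the finite sets are dense in it. For a finite set $I$, call a map $q:2^I\to E$ \textbf{short} if $\|q(b)-q(b\sd\{i\})\|<\mu(i)$ for all $b\subset I$ and $i\in I$. This is an open condition on $q$.

\begin{lemma}\label{generic}
There are weights $\mu$ and a $1$-Lipschitz map $Q:Y\to E$ with $Q(\emptyset)=\delta_1$ such that the following hold for all finite $a,I\subset\N$.
\begin{enumerate}
\item The map $b\mapsto Q(a\sd b)$ on $2^I$ is short and takes values in $D$.
\item Let $\varepsilon>0$ be rational, and let $q:2^I\to D$ be short with $\|q(b)-Q(a\sd b)\|<\varepsilon$ for all $b\subset I$. Then there is $i\notin I$ with $\mu(i)=\varepsilon$ and $Q(a\sd b\sd\{i\})=q(b)$ for all $b\subset I$.
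\end{enumerate}
\end{lemma}

\begin{proof}
List the countably many quadruples $(a,I,\varepsilon,q)$, each infinitely often. Suppose that $\mu$ is defined on $n=\{0,\dots,n-1\}$ and that $Q:2^n\to D$ is short. Use the $n$-th quadruple if $a,I\subset n$ and the hypothesis of (2) holds. Otherwise use $(\emptyset,\emptyset,1,\delta_1)$. Put $\mu(n)=\varepsilon$ and $Q(a\sd b\sd\{n\})=q(b)$ for $b\subset I$.

Let $S$ be the finite set on which $Q$ is now defined. Then $\|Q(c)-Q(c')\|<\rho(c,c')$ for distinct $c,c'\in S$. For two old points or two new points this follows from shortness. For $c=a\sd b\sd\{n\}$ and $c'\subset n$ it follows from $\rho(c,c')=\varepsilon+\rho(a\sd b,c')$. So $Q$ is $\lambda$-Lipschitz on $S$ for some rational $0<\lambda<1$. McShane's formula
$$
Q(c)=\min_{c'\in S}\big(Q(c')+\lambda\rho(c,c')\big)
$$
extends it to a short map $2^{n+1}\to D$. This defines $Q$ on all finite sets, and we extend it to $Y$ by continuity.
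\end{proof}

\begin{lemma}\label{lift}
For every $g\in G$ there are a $\mu$-preserving permutation $\sigma$ of $\N$ and $c\in Y$ such that $Q(\sigma(a)\sd c)=gQ(a)$ for all $a\in Y$.
\end{lemma}

\begin{proof}
The map $Q'=g^{-1}Q$ satisfies (1) and (2) with $D'=g^{-1}D$ in place of $D$. An \textbf{$\varepsilon$-match} is a triple $(a,a',\sigma)$, where $a,a'$ are finite sets, $\sigma:I\to I'$ is a $\mu$-preserving bijection of finite sets, and
$$
\|Q(a\sd b)-Q'(a'\sd\sigma(b))\|<\varepsilon\qquad(b\subset I).
$$
Take an $\varepsilon$-match with $\varepsilon$ rational, a number $i\notin I$, and $\varepsilon'>0$. Choose a short map $q:2^{I\cup\{i\}}\to D'$ within $\varepsilon'$ of $b\mapsto Q(a\sd b)$, and so close to it that $\|q(b)-Q'(a'\sd\sigma(b))\|<\varepsilon$ for $b\subset I$. By (2) there is a finite set $a''$ with $\rho(a',a'')=\varepsilon$ and $Q'(a''\sd\sigma(b))=q(b)$ for $b\subset I$.

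Apply (2) again, now to $a''$, $I'$, the number $\mu(i)$ and the map $\sigma(b)\mapsto q(b\cup\{i\})$. We get $i'\notin I'$ with $\mu(i')=\mu(i)$ and $Q'(a''\sd\sigma(b)\sd\{i'\})=q(b\cup\{i\})$. After setting $\sigma(i)=i'$, the triple $(a,a'',\sigma)$ is an $\varepsilon'$-match. Symmetrically, we can add any number to the range of $\sigma$, at the cost of moving $a$ by $\varepsilon$.

Start from the $2$-match $(\emptyset,\emptyset,\emptyset)$ and alternate these two steps. We obtain $2^{1-n}$-matches $(a_n,a_n',\sigma_n)$ such that $\sigma=\bigcup\sigma_n$ is a permutation of $\N$ and $a_n,a_n'$ converge in $Y$ to some $a_\infty,a'_\infty$. Then $Q(a_\infty\sd b)=Q'(a'_\infty\sd\sigma(b))$ for finite $b$, hence for all $b\in Y$. Take $c=a'_\infty\sd\sigma(a_\infty)$.
\end{proof}

\begin{lemma}\label{fence}
There are a nonempty compact set $L\subset2^\N\times[0,1]$, a dense $G_\delta$ set $L^\circ\subset L$ and a continuous map $\Gamma:L^\circ\to G$ with the following property. For each $g\in G$, some homeomorphism $\psi$ of $L$ satisfies $\psi(L^\circ)=L^\circ$ and $\Gamma(\psi(\ell))=g\Gamma(\ell)$ for $\ell\in L^\circ$.
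\end{lemma}

\begin{proof}
The map $\iota(a)=(a,\exp(-\mu(a)))$ is a topological embedding of $Y$ into $2^\N\times[0,1]$. It is clearly continuous. Conversely, if $\iota(a_n)\to\iota(a)$, then
$$
\rho(a_n,a)=\mu(a_n)-\mu(a)+2\mu(a\setminus a_n)\to0
$$
by dominated convergence. The set $O=\{\delta_g:g\in G\}$ is homeomorphic to $G$, so it is $G_\delta$ in $E$. Hence $L^\circ=\iota(Q^{-1}(O))$ is a nonempty Polish space, and it is a dense $G_\delta$ in its closure $L$. Define $\Gamma$ by $Q(a)=\delta_{\Gamma(\iota(a))}$.

Given $g$, take $\sigma$ and $c$ from Lemma \ref{lift}. Since $\mu(c)<\infty$, the function $\Delta(a)=\mu(c)-2\mu(c\cap\sigma(a))$ is continuous on all of $2^\N$. Thus
$$
\psi(a,u)=\big(\sigma(a)\sd c,\ u\exp(-\Delta(a))\big)
$$
is a homeomorphism of $2^\N\times\R$. For $a\in Y$ we have $\mu(\sigma(a)\sd c)=\mu(a)+\Delta(a)$, so $\psi(\iota(a))=\iota(\sigma(a)\sd c)$. Therefore $\psi$ maps $L^\circ$ and $L$ onto themselves, and $\Gamma\circ\psi=g\Gamma$.
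\end{proof}

\begin{proof}[Proof of Theorem \ref{planar}]
By Fact \ref{BK} we may assume that $G$ acts continuously on a Polish space $X$. Let $(U_i)_{i\geq0}$ be a basis of $X$. Regard $L$ as a nowhere dense subset of $[0,1]^2$. Let $(\ell_n)$ be a dense sequence in $L^\circ$ in which every term occurs infinitely often. Recursively choose pairwise disjoint sets $T_{i,n}\subset\R^2\setminus L$, where $T_{i,n}$ is a star made of $i+3$ segments and lies within distance $2^{-i-n}$ of $\ell_n$. For $x\in X$ put
$$
N_i(x)=\{n:\Gamma(\ell_n)^{-1}x\in U_i\},\qquad K(x)=L\cup\bigcup_{i}\bigcup_{n\in N_i(x)}T_{i,n}.
$$
The set $K(x)$ is compact and each star is clopen in it. The map $x\mapsto K(x)$ is Borel, since $\{x:K(x)\cap V\neq\emptyset\}$ is open for every open $V$. The points of $L$ at which the stars of $K(x)$ with $i+3$ legs accumulate form the set
$$
L_i(x)=\overline{\{\ell_n:n\in N_i(x)\}}=\overline{\{\ell\in L^\circ:\Gamma(\ell)^{-1}x\in U_i\}}.
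$$

Suppose that $y=gx$, and take $\psi$ from Lemma \ref{fence}. Then $\psi(L_i(x))=L_i(y)$. The sequences $(\psi(\ell_n))_{n\in N_i(x)}$ and $(\ell_n)_{n\in N_i(y)}$ are dense in $L_i(y)$ and repeat each term infinitely often. By back and forth we match their indices bijectively, so that the $k$-th matched pair of points is at distance less than $2^{-i-k}$. Extend $\psi$ by arbitrary homeomorphisms between the matched stars. For each $\varepsilon>0$, all but finitely many stars $T_{i,n}$ are within $\varepsilon$ of $\ell_n$ and have image within $\varepsilon$ of $\psi(\ell_n)$. So the extension is a homeomorphism $K(x)\to K(y)$.

Conversely, let $\psi:K(x)\to K(y)$ be a homeomorphism. The components of $L$ are points and arcs, so $\psi(L)=L$ and $\psi(L_i(x))=L_i(y)$ for all $i$. By the Baire category theorem there is $\ell\in L^\circ$ with $\psi(\ell)\in L^\circ$. If $\Gamma(\ell)^{-1}x\in U_i$, then $\psi(\ell)\in L_i(y)$, and so $\Gamma(\psi(\ell))^{-1}y\in\overline{U_i}$. Hence $\Gamma(\ell)^{-1}x=\Gamma(\psi(\ell))^{-1}y$, and $x,y$ lie in the same orbit.
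\end{proof}

\section{Auxiliary functions}\label{aux}

From now on $Z$ is a fixed algebraic manifold. After rescaling we assume that $Z\subset[-1,1]^{n-2}$, and we put $P=[-1,1]^n$. Fix $\omega_*\in\T^2$ with $\inf_{m\neq0}|m|^3|e(m\cdot\omega_*)-1|>0$; almost every vector has this property. Then fix $0<r<1/10$ so small that
\begin{equation}\label{smallr}
\sum_{m\in\ZZ^2\setminus\{0\}}\frac{(2n+2)(2r)^{|m|}}{|e(m\cdot\omega_*)-1|}<\frac14 .
\end{equation}
For integers $q\geq1$ put
$$
v_q=(1,q)\in\ZZ^2,\qquad \kappa_q=\frac{r^q}{2\pi i\,q\sqrt{\pi q}}.
$$

\textbf{The first function.} We need an angle $A(s,x)$ such that $e(A)$ is rational and some high Fourier coefficients of $A$ are nearly affine in $s$. For $s\in\C$ with $|s|\leq5/4$ and $x=(x_1,x_2)\in\T^2$, let
$$
R(s,u)=1-\frac{\sin^2\pi u}{(3+s)^2},\qquad
A(s,x)=\frac1\pi\,{\rm Im}\sum_{q\geq1}\frac{r^q}{q}R(s,x_1)^qe(qx_2).
$$
Put $b=(3+s)^{-2}$. Then $|b|\geq1/19$ and ${\rm Re}(1/b)\geq(7/4)^2-(5/4)^2=3/2$. Hence $2\,{\rm Re}\,b\geq3|b|^2$, and $|1-bv|^2\leq1-2|b|^2v$ for $0\leq v\leq1$. It follows that
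\begin{equation}\label{gauss}
|R(s,u)|\leq\exp(-u^2/100)\qquad(|u|\leq1/2).
\end{equation}
In particular the series converges, and
\begin{equation}\label{rational}
e(A(s,x))=\frac{\overline{1-rR(s,x_1)e(x_2)}}{1-rR(s,x_1)e(x_2)} .
\end{equation}

\begin{lemma}\label{A}
We have $A_0=0$ and $|A_m(s)|\leq r^{|m|}$. If the second coordinate of $m$ is nonnegative, then $A_m$ is holomorphic in $s$. Moreover $A_{v_q}(s)/\kappa_q\to3+s$ as $q\to\infty$, uniformly for $|s|\leq5/4$.
\end{lemma}

\begin{proof}
We have $A_{(j,0)}=0$ and $A_{-m}=\overline{A_m}$, and for $q\geq1$
$$
A_{(j,q)}(s)=\frac{r^q}{2\pi i\,q}\int_{-1/2}^{1/2}R(s,u)^qe(-ju)\,du .
$$
The integral vanishes for $|j|>q$, since $R^q$ is a trigonometric polynomial of degree $q$. This gives the first assertions. For the last one take $j=1$ and substitute $u=v/\sqrt q$. The integrand converges to $\exp(-\pi^2v^2/(3+s)^2)$ uniformly for bounded $v$, and \eqref{gauss} controls the tails. Thus, uniformly in $s$,
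$$
\frac{A_{v_q}(s)}{\kappa_q}\to\sqrt\pi\int_\R\exp\Big(-\frac{\pi^2v^2}{(3+s)^2}\Big)dv=3+s.\qedhere
$$
\end{proof}

\textbf{The second function.} Fix a rationally independent vector $(\beta_0,\beta_0',\dots,\beta_n,\beta_n')$ in $\T^{2n+2}$. For $p=(p_1,\dots,p_n)\in P$ put $p_0=0$ and
$$
B(p,x)=\sum_{j=0}^n\Big(A\big(p_j,x+(0,\beta_j)\big)+A\big(p_j,x+(0,\beta'_j)\big)\Big).
$$

\begin{lemma}\label{B}
We have $B_0=0$ and $\|B_m\|\leq(2n+2)r^{|m|}$. The sequence $B_{v_q}/\kappa_q$ is bounded in $C(P)$. Every affine function $P\to\C$ has a positive multiple which is the limit of a subsequence of it.
\end{lemma}

\begin{proof}
The bounds follow from Lemma \ref{A}, which also gives
$$
B_{v_q}(p)/\kappa_q=\sum_{j=0}^n\big(e(q\beta_j)+e(q\beta_j')\big)(3+p_j)+o(1).
$$
By Kronecker's theorem, every function $\sum_j\lambda_j(3+p_j)$ with $|\lambda_j|\leq2$ is a subsequential limit. The functions $3+p_j$, $0\leq j\leq n$, span the affine functions.
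\end{proof}

\textbf{The family.} Write $S^2=\{(h,w)\in\R\times\C:h^2+|w|^2=1\}$ and $M=Z\times S^2\times\T^2\times\T\times\T^2$. For $\vartheta=(\omega,\gamma,\omega')\in\T^2\times\T\times\T^2$ and $t\in[0,1]$, define
\begin{multline}\label{family}
f_{\vartheta,t}(z,h,w,x,y,x')\\
=\big(z,\ h,\ w\,e(A(e(y),x')),\ x+\omega,\ y+\gamma+B(p,x),\ x'+\omega'\big).
\end{multline}
Here and below $p=(z,h,t)\in P$.

\begin{lemma}\label{basic}
The maps $f_{\vartheta,t}$ form an algebraic family of volume-preserving distal diffeomorphisms. If $\vartheta$ is rationally independent, they have no periodic points.
\end{lemma}

\begin{proof}
The map first rotates $S^2$, then translates $y$, and then translates $(x,x')$. Each step moves one factor of $M$ by an isometry which depends only on the other factors. So it preserves the product volume, and by \eqref{rational} it and its inverse are rational with nonvanishing denominators.

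Take two distinct points. If they differ in $(z,h,x,x')$, their distance in these coordinates is constant under iteration. If they agree there and differ in $y$, the difference in $y$ is constant. Otherwise their distance in $w$ is constant. This proves distality. The last claim is seen in the coordinate $x$.
\end{proof}

\section{Choice of the frequencies}\label{freq}

This section is devoted to the following normal form.

\begin{theorem}\label{normal}
Let $\varphi_j:P\to[0,1]$, $j\geq1$, be continuous. There are a rationally independent $\vartheta\in\T^5$ and functions $u_j(\zeta)=\cos2\pi(k_j\cdot\zeta+\theta_j)$ on $\T^5$, with the vectors $\pm k_j\in\ZZ^5$ pairwise distinct, such that the series
$$
\Psi(p,\zeta)=\sum_{j\geq1}\varphi_j(p)\big(u_j(\zeta+\vartheta)-u_j(\zeta)\big)
$$
converges uniformly, and such that for every $t$ the map $f_{\vartheta,t}$ is topologically conjugate to
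$$
g_t(z,h,w,\zeta)=\big(z,\ h,\ w\,e(\Psi(p,\zeta)),\ \zeta+\vartheta\big).
$$
\end{theorem}

We first show how to create one small divisor of prescribed size without disturbing the others. Let $d\geq0$ and let $\alpha\in\T^d$ be rationally independent. For $k=(\nu,m)$ in $\Lambda=\ZZ^d\times(\ZZ^2\setminus\{0\})$ and $\omega\in\T^2$, put
$$
D_k(\omega)=e(\nu\cdot\alpha+m\cdot\omega)-1.
$$
Call $\omega$ \textbf{Diophantine} (over $\alpha$) if $\inf_{k\in\Lambda}|k|^\tau|D_k(\omega)|>0$ for some $\tau>0$. By the Borel--Cantelli lemma, almost every $\omega$ is Diophantine.

\begin{lemma}\label{resonance}
Let $c_k=c_{-k}\geq0$, $k\in\Lambda$, decay faster than every power of $|k|$. Let $\delta_q$ be positive numbers tending to $0$ such that
\begin{equation}\label{hyp}
\sum_\nu\sup_q\Big(\frac{c_{(\nu,v_q)}}{\delta_q}\Big)^{1/2}<\infty,\qquad
\lim_{q\to\infty}\sum_{j\geq2}\sum_\nu\Big(\frac{c_{(\nu,jv_q)}}{\delta_q}\Big)^{1/2}=0 .
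\end{equation}
Let $\omega$ be Diophantine, $\nu_0\in\ZZ^d$ and $0<\varepsilon<1$. For every sufficiently large $q$ there is a Diophantine $\tilde\omega$ within $\varepsilon$ of $\omega$ such that, with $k_0=(\nu_0,v_q)$,
$$
\delta_q\leq|D_{k_0}(\tilde\omega)|\leq(1+\varepsilon)\delta_q,\qquad
\sum_{k\neq\pm k_0}c_k\Big|\frac1{D_k(\tilde\omega)}-\frac1{D_k(\omega)}\Big|<\varepsilon .
$$
\end{lemma}

\begin{proof}
Let $\tau$ be a Diophantine exponent of $\omega$, and let $\mathcal O$ be the ball of radius $N^{-2\tau-2}$ around $\omega$. As $N\to\infty$, we have $|D_k(\tilde\omega)^{-1}-D_k(\omega)^{-1}|=O(1/N)$ uniformly for $|k|\leq N$ and $\tilde\omega\in\mathcal O$. The area $|\mathcal O|$ is a constant times a power of $N$, while the $c_k$ decay rapidly. Put $C_0=\int_\T|e(u)-1|^{-1/2}du<\infty$. We can fix $N$ so large that the radius of $\mathcal O$ is less than $\varepsilon$ and
\begin{gather}
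\sup_{\tilde\omega\in\mathcal O}\sum_{|k|\leq N}c_k\Big|\frac1{D_k(\tilde\omega)}-\frac1{D_k(\omega)}\Big|+\sum_{|k|>N}\frac{c_k}{|D_k(\omega)|}<\frac\varepsilon2,\label{head}\\
C_0\sum_{|k|>N}c_k^{1/2}<(\varepsilon/2)^{1/2}|\mathcal O|.\label{tail}
\end{gather}

For large $q$, the interval $I_q=\{u\in[0,\frac12]:\delta_q\leq|e(u)-1|\leq(1+\varepsilon)\delta_q\}$ has length at least $\varepsilon\delta_q/2\pi$. Let $\mu_q$ be normalized Lebesgue measure on
$$
\{\tilde\omega\in\T^2:\nu_0\cdot\alpha+v_q\cdot\tilde\omega\in I_q\}.
$$
Its Fourier coefficients vanish outside $\ZZ v_q$. So $\mu_q$ tends weakly to Lebesgue measure, and $\mu_q(\mathcal O)\to|\mathcal O|$. We estimate, term by term, the $\mu_q$-integral of
$$
T_q(\tilde\omega)=\sum_{|k|>N,\ k\neq\pm k_0}\big(c_k/|D_k(\tilde\omega)|\big)^{1/2}.
$$

Let $k=(\nu,m)$ with $m\notin\ZZ v_q$. Since $v_q$ is primitive, no nonzero multiple of $m$ is in $\ZZ v_q$. Hence $m\cdot\tilde\omega$ is uniformly distributed under $\mu_q$, and the term has integral $C_0c_k^{1/2}$.

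Let $k=(\nu,jv_q)$ with $j\neq0$. Then $D_k(\tilde\omega)=e((\nu-j\nu_0)\cdot\alpha+ju)-1$, where $u$ is uniformly distributed in $I_q$. For $\lambda\leq1$, the mean of $|e(\cdot)-1|^{-1/2}$ over any real interval of length at least $\lambda$ is $O(\lambda^{-1/2})$. So the term has integral at most $C(c_k/\delta_q)^{1/2}$, where $C$ depends only on $\varepsilon$. By \eqref{hyp}, the total contribution of $|j|\geq2$ tends to $0$.

It remains to consider $j=1$ and $\nu\neq\nu_0$, the case $j=-1$ being symmetric. For fixed $\nu$ we have $(\nu-\nu_0)\cdot\alpha\neq0$, so $|D_k|$ is bounded below on the support of $\mu_q$ for large $q$, while $c_k\to0$. Each of these integrals therefore tends to $0$. By \eqref{hyp} and dominated convergence, so does their sum.

By \eqref{tail} we conclude that $\int T_q\,d\mu_q<(\varepsilon/2)^{1/2}\mu_q(\mathcal O)$ for large $q$. Then $T_q^2<\varepsilon/2$ on a subset of $\mathcal O\cap{\rm supp}\,\mu_q$ of positive measure. Pick a Diophantine $\tilde\omega$ in this subset. The sum of $c_k/|D_k(\tilde\omega)|$ over $|k|>N$, $k\neq\pm k_0$, is at most $T_q(\tilde\omega)^2$. Together with \eqref{head}, this proves the lemma.
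\end{proof}

\textbf{The first level.} Here we take $d=0$. Let $\A$ be the Banach algebra of continuous functions $U:P\times\T^2\to\C$ with
$$
\|U\|_\A=\sum_{m\in\ZZ^2}2^{|m|}\|U_m\|<\infty .
$$
For Diophantine $\omega$, the real function $U^\omega=\sum_{m\neq0}B_m(p)e(m\cdot x)/D_m(\omega)$ belongs to $\A$ and solves
\begin{equation}\label{cohom}
U(p,x+\omega)-U(p,x)=B(p,x).
\end{equation}
Put $S^\omega=e(U^\omega)\in\A$. The next lemma says that a new resonance multiplies a Fourier coefficient of $S^\omega$ by an arbitrary affine function.

\begin{lemma}\label{multiply}
Let $\omega$ be Diophantine, let $\nu\in\ZZ^2$, let $\ell:P\to\C$ be affine, and let $\varepsilon>0$. There are a Diophantine $\tilde\omega$ within $\varepsilon$ of $\omega$, a vector $\tilde\nu\in\ZZ^2$ and $\lambda\in\C$ such that
$$
\|U^{\tilde\omega}-U^\omega\|_\A<\varepsilon,\qquad\|\lambda S^{\tilde\omega}_{\tilde\nu}-\ell S^\omega_\nu\|<\varepsilon .
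$$
\end{lemma}

\begin{proof}
By Lemma \ref{B}, after rescaling $\ell$ we may assume that $B_{v_q}/\kappa_q\to\ell$ along a subsequence. Fix $a>0$ with $2a\|\ell\|<\varepsilon$. The numbers $c_m=2^{|m|}\|B_m\|$ and $\delta_q=2^q|\kappa_q|/a$ satisfy \eqref{hyp}, because $c_{v_q}/\delta_q$ is bounded and $c_{jv_q}/\delta_q=O(q^{3/2}(2r)^{(j-1)q})$.

Apply Lemma \ref{resonance} with tolerances tending to $0$. Along a further subsequence of $q$ we obtain Diophantine vectors $\tilde\omega\to\omega$ such that
$$
U^{\tilde\omega}=U^\omega+V+V',\qquad V=b(p)e(v_q\cdot x)+\overline{b(p)}e(-v_q\cdot x),\qquad\|V'\|_\A\to0 .
$$
Here $V'$ also removes the old terms of $U^\omega$ at $\pm v_q$, whose norm tends to $0$. The new coefficient is
$$
b=B_{v_q}/D_{v_q}(\tilde\omega)=a2^{-q}\chi_q\,(\ell+o(1)),
$$
where $\chi_q$ is a constant of modulus $1$. In particular $\|V\|_\A\to2a\|\ell\|<\varepsilon$ and $\|V\|=O(2^{-q})$. Now write
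$$
S^{\tilde\omega}=S^\omega+2\pi i\,VS^\omega+S^\omega\big(e(V)-1-2\pi iV\big)+S^\omega e(V)\big(e(V')-1\big),
$$
and take the Fourier coefficient at $\tilde\nu=\nu+v_q$. Note that $|\tilde\nu|\geq q-|\nu|$. The first summand is a fixed element of $\A$ and the last tends to $0$ in $\A$, so both contribute $o(2^{-q})$. The third is $O(4^{-q})$ in the supremum norm. The second contributes $2\pi i(bS^\omega_\nu+\bar bS^\omega_{\nu+2v_q})$. Therefore
$$
S^{\tilde\omega}_{\tilde\nu}=2\pi i\,a2^{-q}\chi_q\big(\ell S^\omega_\nu+o(1)\big)
$$
uniformly on $P$, and it suffices to take $q$ large.
\end{proof}

\begin{lemma}\label{universal}
There are a rationally independent $\omega\in\T^2$ and a real solution $U\in\A$ of \eqref{cohom} such that every continuous $\varphi:P\to[0,\infty)$ is a uniform limit of functions $\lambda\,e(U)_\nu$ with $\lambda\in\C$ and $\nu\in\ZZ^2$.
\end{lemma}

\begin{proof}
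Let $\Pi$ be the closure in $C(P,\C)$ of the set of finite products of affine functions. It is closed under products. If $\ell$ is affine, then $1+\ell^j/N$ splits into affine factors, so $\exp(\ell^j)=\lim_N(1+\ell^j/N)^N$ lies in $\Pi$. By polarization, every complex polynomial is a finite sum of powers of affine functions. By the Weierstrass theorem, $\Pi$ contains $\exp F$ for every continuous $F:P\to\C$.

Call a pair $(\omega,U^\omega)$ \textbf{good} if $\omega$ is Diophantine and $\|U^\omega\|_\A<1/4$. Let $\Omega$ be the closure of the good pairs in $\T^2\times\A$. It is complete, and it is nonempty by \eqref{smallr}. For every $(\omega,U)\in\Omega$ the function $U$ is real and satisfies \eqref{cohom}. For each $m\neq0$, the condition $m\cdot\omega\neq0$ defines a dense open subset of $\Omega$.

For a continuous $\varphi>0$ and $\varepsilon>0$, consider the open set
$$
\{(\omega,U)\in\Omega:\|\lambda\,e(U)_\nu-\varphi\|<\varepsilon\text{ for some }\lambda,\nu\}.
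$$
We claim that it is dense. Take a good pair $(\omega,U^\omega)$. Since $|U^\omega|<1/4$, the function $S_0^\omega$ has positive real part. So $\varphi/S^\omega_0$ has a continuous logarithm, and there are affine functions with $\|\ell_1\cdots\ell_JS^\omega_0-\varphi\|<\varepsilon/2$. Apply Lemma \ref{multiply} $J$ times with small tolerances, starting from $\nu=0$. At step $i$ use the function $\ell_i$ multiplied by the scalar obtained at the previous step (by $1$ when $i=1$). We get a good pair $(\tilde\omega,U^{\tilde\omega})$, as close as we like to the given one, with $\|\lambda S^{\tilde\omega}_{\tilde\nu}-\ell_1\cdots\ell_JS^\omega_0\|<\varepsilon/2$ for some $\lambda,\tilde\nu$. This proves the claim.

Let $\varphi$ run over a countable dense set of positive functions and $\varepsilon$ over the positive rationals. The Baire category theorem finishes the proof.
\end{proof}

\textbf{The second level.}

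\begin{proof}[Proof of Theorem \ref{normal}]
Take $\omega$ and $U$ from Lemma \ref{universal}. Choose $\gamma$ so that $\alpha=(\omega,\gamma)\in\T^3$ is rationally independent. We now use the notation of Lemma \ref{resonance} with $d=3$ and this $\alpha$.

Replace the coordinate $y$ by $y_0=y-U(p,x)$, and put $\xi=(x,y_0)$ and $\zeta=(\xi,x')$. By \eqref{cohom}, for any $\vartheta=(\alpha,\omega')$ the map $f_{\vartheta,t}$ becomes
\begin{equation}\label{step}
(z,h,w,\zeta)\mapsto\big(z,h,w\,e(\Phi(p,\zeta)),\zeta+\vartheta\big),
\end{equation}
where
$$
\Phi(p,\zeta)=A(S(p,\xi),x'),\qquad S(p,\xi)=e(y_0+U(p,x)).
$$
The function $\Phi$ does not depend on $\omega'$. The Fourier coefficient of $S$ at $(m,1)\in\ZZ^2\times\ZZ$ is $e(U)_m$. Hence every continuous $\varphi\geq0$ is a uniform limit of functions $\lambda S_\nu$ with $\lambda\neq0$ and $\nu\in\ZZ^3\setminus\{0\}$.

All $\xi$-derivatives of $S$ are continuous on $P\times\T^3$, and $|S|=1$. Let $F$ be bounded and holomorphic on $\{|s|<5/4\}$. Cauchy's estimates and integration by parts give
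$$
\|(F\circ S)_\nu\|\leq C_l\|F\|(1+|\nu|)^{-l}
$$
for every $l$, with $C_l$ independent of $F$. We have $\Phi_{(\nu,m)}=(A_m\circ S)_\nu$ and $\Phi_{-k}=\overline{\Phi_k}$. So Lemma \ref{A} yields $\Phi_{(\nu,0)}=0$ and
\begin{gather}
\|\Phi_{(\nu,m)}\|\leq C_l\,r^{|m|}(1+|\nu|)^{-l},\qquad\|\Phi_{(\nu,v_q)}\|\leq C'_l\,|\kappa_q|(1+|\nu|)^{-l},\label{decay}\\
\lim_{q\to\infty}\|\Phi_{(\nu,v_q)}/\kappa_q-S_\nu\|=0\qquad(\nu\neq0).\label{limit}
\end{gather}
For $\omega'$ Diophantine over $\alpha$, the function
$$
W^{\omega'}(p,\zeta)=\sum_{k\in\Lambda}\Phi_k(p)e(k\cdot\zeta)/D_k(\omega')
$$
is real and continuous, and $W^{\omega'}(p,\zeta+(\alpha,\omega'))-W^{\omega'}(p,\zeta)=\Phi(p,\zeta)$.

Start with any Diophantine $\omega_0'$ and any closed ball $\mathcal O_0$ around it. For $j\geq1$ we construct a Diophantine $\omega'_j$, a closed ball $\mathcal O_j\subset\mathcal O_{j-1}$ of positive radius centered at $\omega_j'$, and a function $u_j$ as in the statement. Writing $W_j=W^{\omega'_j}$, we require:
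\begin{enumerate}
\item $\|W_j-W_{j-1}-\varphi_ju_j\|<2^{-j}$;
\item $D_k(\omega')\neq0$ for all $\omega'\in\mathcal O_j$ and all $k\in\Lambda$ with $|k|\leq j$;
\item $|W_j(p,\zeta+(\alpha,\omega'))-W_j(p,\zeta)-\Phi(p,\zeta)|<2^{-j}$ for all $\omega'\in\mathcal O_j$ and all $p,\zeta$.
\end{enumerate}

At step $j$ take a small $\varepsilon>0$, and choose $\lambda\neq0$ and $\nu\neq0$ with $\|\lambda S_\nu-\varphi_j/2\|<\varepsilon$. By \eqref{decay}, the numbers $c_k=\|\Phi_k\|$ and $\delta_q=|\kappa_q/\lambda|$ satisfy the hypotheses of Lemma \ref{resonance}. Apply that lemma to $\omega'_{j-1}$ and $\nu$. Take $q$ larger than at all earlier steps, and so large that $k_j=(\nu,v_q)$ satisfies
$$
\|\lambda\Phi_{k_j}/\kappa_q-\varphi_j/2\|<\varepsilon,\qquad c_{k_j}/|D_{k_j}(\omega'_{j-1})|<\varepsilon .
$$
This is possible by \eqref{limit} and \eqref{decay}. Call the resulting vector $\omega'_j$. In the product
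$$
\frac{\Phi_{k_j}}{D_{k_j}(\omega'_j)}=\frac{\kappa_q}{\lambda D_{k_j}(\omega'_j)}\cdot\frac{\lambda\Phi_{k_j}}{\kappa_q},
$$
the first factor is a constant whose modulus lies between $1/(1+\varepsilon)$ and $1$. Let $2\pi\theta_j$ be its argument. The product is then within $2\varepsilon$ of $e(\theta_j)\varphi_j/2$. Summing over all frequencies gives $\|W_j-W_{j-1}-\varphi_ju_j\|<7\varepsilon$. For small $\varepsilon$ we get (1), and $\omega_j'$ is interior to $\mathcal O_{j-1}$. Conditions (2) and (3) hold once $\mathcal O_j$ is small enough.

Take $\omega'\in\bigcap_j\mathcal O_j$ and $\vartheta=(\alpha,\omega')$. By (2), $\vartheta$ is rationally independent. By (1), $W_j-\sum_{i\leq j}\varphi_iu_i$ converges uniformly to a continuous function $W$. By (3), the series $\Psi$ converges uniformly and
$$
\Phi(p,\zeta)=W(p,\zeta+\vartheta)-W(p,\zeta)+\Psi(p,\zeta).
$$
The homeomorphism which replaces $w$ by $w\,e(-W(p,\zeta))$ conjugates \eqref{step} to $g_t$.
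\end{proof}

\section{Topological conjugacy of algebraic diffeomorphisms}\label{final}

We now prove Theorem \ref{Main2} for the family \eqref{family}. Let $(K_t)$ be a continuous path of nonempty compact subsets of $Z$. In place of the height $h$ we use $\eta=\tan(\pi h/2)\in[-\infty,\infty]$, so the poles of $S^2$ are $\eta=\pm\infty$. Put
$$
a_t(z)=1/{\rm dist}(z,K_t)\in(0,\infty],\qquad\chi(v)=\max(0,\min(1,v)),
$$
and
$$
\varphi_j(z,\eta,t)=\chi\big(\min(\eta,j)-a_t(z)\big).
$$
Each $\varphi_j$ is continuous on $Z\times[-\infty,\infty]\times[0,1]$. View it as a function of $(z,h,t)$ and extend it to a continuous function $P\to[0,1]$. Let $\vartheta$, $u_j$, $\Psi$ and $g_t$ be given by Theorem \ref{normal}. Since $f_{\vartheta,t}$ is conjugate to $g_t$, Theorem \ref{Main2} follows from Lemmas \ref{forward} and \ref{backward} below.

\begin{lemma}\label{forward}
If a homeomorphism $\psi$ of $Z$ maps $K_t$ onto $K_{t'}$, then $g_t$ and $g_{t'}$ are topologically conjugate.
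\end{lemma}

\begin{proof}
For $z\in Z$ write $a=a_t(z)$ and $a'=a_{t'}(\psi(z))$. Each of them is infinite exactly when $z\in K_t$. We define an increasing homeomorphism $\Theta_z$ of $[-\infty,\infty]$. For $z\in K_t$ it is the identity. For $z\notin K_t$ put $b=\min(a,a')-1$. Let $\Theta_z$ be the identity on $[-\infty,b]$, map $[b,a]$ affinely onto $[b,a']$, and be the translation by $a'-a$ on $[a,\infty]$.

The bijection $(z,\eta)\mapsto(\psi(z),\Theta_z(\eta))$ of $Z\times[-\infty,\infty]$ is continuous. This is clear over $Z\setminus K_t$. It also holds over $K_t$, because $b\to\infty$ as $z\to K_t$, and $\Theta_z$ fixes $[-\infty,b]$ pointwise and preserves $[b,\infty]$.

For finite $\eta$ we have $\chi(\Theta_z(\eta)-a')=\chi(\eta-a)$. On a compact subset of $Z\times\R$ both $\eta$ and $\Theta_z(\eta)$ are bounded, so only finitely many terms of
$$
V(z,\eta,\zeta)=\sum_j\big(\varphi_j(\psi(z),\Theta_z(\eta),t')-\varphi_j(z,\eta,t)\big)u_j(\zeta)
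$$
are nonzero there. Thus $V$ is continuous on $Z\times\R\times\T^5$, and
\begin{equation}\label{transfer}
V(z,\eta,\zeta+\vartheta)-V(z,\eta,\zeta)=\Psi(\psi(z),\Theta_z(\eta),t',\zeta)-\Psi(z,\eta,t,\zeta).
\end{equation}
Away from the poles write $w=|w|e(\theta)$, and define
$$
H(z,\eta,\theta,\zeta)=\big(\psi(z),\ \Theta_z(\eta),\ \theta+V(z,\eta,\zeta),\ \zeta\big).
$$
At the poles put $H(z,\pm\infty,\zeta)=(\psi(z),\pm\infty,\zeta)$. The circles of latitude shrink to the poles, so $H$ is continuous there regardless of the behavior of $V$. Hence $H$ is a homeomorphism of $M$, and \eqref{transfer} says that $Hg_t=g_{t'}H$.
\end{proof}

Let $\mathcal E_t$ be the set of points of $M$ at which the family $(g_t^N)_{N\geq0}$ is equicontinuous.

\begin{lemma}\label{equi}
The set $\mathcal E_t$ contains all points with $\eta<a_t(z)$ or $\eta=\infty$. It contains no point with $a_t(z)<\eta<\infty$.
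\end{lemma}

\begin{proof}
On the open invariant set $\{\eta<a_t(z)\}$ all $\varphi_j$ vanish, so $g_t$ is an isometry there. Points with $w=0$ are in $\mathcal E_t$, because $g_t$ preserves $z$, $h$ and $|w|$ and rotates $\zeta$.

Suppose that $(z,h,w,\zeta_0)\in\mathcal E_t$ and $a_t(z)<\eta<\infty$. Put $\Sigma_N(\zeta)=\sum_{i<N}\Psi(p,\zeta+i\vartheta)$. Since $w\neq0$, there is a ball $\mathcal O$ around $\zeta_0$ on which $|e(\Sigma_N(\zeta))-e(\Sigma_N(\zeta_0))|<1$ for all $N$. As $\mathcal O$ is connected, $|\Sigma_N(\zeta)-\Sigma_N(\zeta_0)|<1/2$ on $\mathcal O$. By minimality there is $l$ such that every $\zeta$ satisfies $\zeta+i\vartheta\in\mathcal O$ for some $0\leq i\leq l$. For such $i$ we have $|\Sigma_N(\zeta+i\vartheta)-\Sigma_N(\zeta)|\leq2l\|\Psi\|$. So the oscillation of $\Sigma_N$ on $\T^5$ is bounded independently of $N$. Since $\Sigma_N$ has mean zero, $\sup_N\|\Sigma_N\|<\infty$.

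On the other hand, Parseval's identity gives
$$
\int_{\T^5}\Sigma_N^2\,d\zeta=\sum_j\varphi_j(p)^2\big(1-\cos(2\pi Nk_j\cdot\vartheta)\big).
$$
Each $k_j\cdot\vartheta$ is nonzero in $\T$. Averaging the partial sums over $N$, we obtain $\sum_j\varphi_j(p)^2<\infty$. But $\varphi_j(p)=\chi(\eta-a_t(z))>0$ for all $j\geq\eta$, a contradiction.
\end{proof}

\begin{lemma}\label{backward}
Let $K_t$ and $K_{t'}$ be nowhere dense. If $g_t$ and $g_{t'}$ are topologically conjugate, then some homeomorphism of $Z$ maps $K_t$ onto $K_{t'}$.
\end{lemma}

\begin{proof}
By Lemma \ref{equi} and the density of $Z\setminus K_t$, the closure of $M\setminus\mathcal E_t$ is $\{\eta\geq a_t(z)\}$. The interior of this set is $\{\eta>a_t(z)\}$. Using Lemma \ref{equi} again,
$$
X_t:=\mathcal E_t\cap{\rm int}\,\overline{M\setminus\mathcal E_t}=(Z\setminus K_t)\times\{\infty\}\times\T^5,
$$
and similarly for $t'$. A conjugacy maps $\mathcal E_t$ onto $\mathcal E_{t'}$, and hence $X_t$ onto $X_{t'}$. It therefore preserves their common closure $Z\times\{\infty\}\times\T^5$. The orbit closures in this set are the tori $\{z\}\times\{\infty\}\times\T^5$, and the conjugacy permutes them. The induced homeomorphism of $Z$ maps $Z\setminus K_t$ onto $Z\setminus K_{t'}$.
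\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
Let $d=\dim Z\geq4$. Identify an open subset of $Z$ with $\R^d$, and regard the sets $K_t$ given by Fact \ref{path} as subsets of $\R^2\times\{0\}\subset Z$. They are nowhere dense. Take $\vartheta$ from Theorem \ref{Main2} and put $f_t=f_{\vartheta,t}$. Lemma \ref{basic} shows that this is an algebraic family with the stated dynamical properties. By Theorem \ref{Main2} and Fact \ref{Klee},
$$
f_t\text{ and }f_{t'}\text{ are conjugate}\iff K_t\text{ and }K_{t'}\text{ are homeomorphic}.
$$
The map $K\mapsto\min\{t:K_t=K\}$ is Borel, because its sublevel sets are compact. Composing it with the reductions of Theorem \ref{planar}, we reduce every orbit equivalence relation to conjugacy in the family $(f_t)$. In the other direction, the continuous map $t\mapsto f_t$ reduces this relation to the conjugacy relation of the Polish group ${\rm Homeo}(M)$.
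\end{proof}

\end{document}
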